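# Spines of minimal dimension for all lattices in Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lacoste proved that a lattice $\Gamma$ in the isometry group of a symmetric space $S$ of non-compact type has a classifying space for proper actions of dimension $\operatorname{vcd}\Gamma$. We show that such a space can be found inside $S$, as a cocompact equivariant deformation retract. This answers a question of Aramayona, Degrijse, Martínez-Pérez and Souto. We prove the corresponding statement for every lattice in every Lie group with finitely many components.

## 1. Introduction

Let a discrete group $\Gamma$ act smoothly and properly on a manifold $X$. A *spine* is a cocompact invariant subcomplex $Z$ of an invariant triangulation of $X$, such that $X$ admits an equivariant strong deformation retraction onto $Z$.

Suppose that $X$ is a model for $\underline E\Gamma$, that is, $X^H$ is contractible for every finite subgroup $H$. Then every spine is also a model, so
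$$\operatorname{cd}_{\mathbb Q}\Gamma\le \operatorname{vcd}\Gamma\le \underline{\operatorname{gd}}\,\Gamma\le \dim Z. \tag{1}$$
Here $\underline{\operatorname{gd}}\,\Gamma$ is the least dimension of a $\Gamma$-CW model for $\underline E\Gamma$. The term $\operatorname{vcd}\Gamma$ is omitted if $\Gamma$ is not virtually torsion-free.

### Previous results

Aramayona, Degrijse, Martínez-Pérez and Souto [ADMS] proved $\underline{\operatorname{gd}}\,\Gamma=\operatorname{vcd}\Gamma$ for lattices in classical simple Lie groups. Lacoste [L1] extended this to all lattices in $\operatorname{Isom}(S)$, for $S$ a symmetric space of non-compact type without Euclidean factors. Both papers produce abstract complexes. The introduction of [ADMS] leaves open whether $S$ has a spine of dimension $\operatorname{vcd}\Gamma$.

Such spines had been constructed in these cases:

- $\mathrm{SL}_n(\mathbb Z)$ and, more generally, arithmetic groups acting on linear symmetric spaces (Soulé [So], Ash [A1, A2]);
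- arithmetic groups of $\mathbb Q$-rank one (Yasaki [Y]), and lattices of real rank one (see [ADMS]);
- torsion-free subgroups of finite index in $\mathrm{Sp}_4(\mathbb Z)$ (MacPherson and McConnell [MM]).

Lacoste [L2] surveys the problem and shows that the natural construction using shortest vectors fails for $\mathrm{Sp}_{2g}(\mathbb Z)$ and $\operatorname{Aut}(\mathrm{SL}_n(\mathbb Z))$.

### New results

**Theorem A.** *Let $G$ be a Lie group with finitely many components, $K$ a maximal compact subgroup, and $\Gamma\subset G$ a lattice. Then $G/K$ has a spine of dimension $\operatorname{cd}_{\mathbb Q}\Gamma$, so that equality holds throughout (1).*

*In particular, for every symmetric space $S$ of non-compact type and every lattice $\Gamma\subset\operatorname{Isom}(S)$, the space $S$ has a spine of dimension $\operatorname{vcd}\Gamma$.*

This strengthens the main theorem of [L1] in two ways. The model is a deformation retract of the symmetric space itself, and $G$ need be neither semisimple nor linear. For example, Siegel space has an $\mathrm{Sp}_{2g}(\mathbb Z)$-equivariant spine of dimension $g^2$ for every $g$. Our spines depend on choices; we do not claim a canonical description like that of the well-rounded retract.

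The main tool is a general topological theorem. A *$\Gamma$-complex* is a simplicial complex with a simplicial $\Gamma$-action that has finitely many orbits of simplices, and in which the stabilizer of each simplex is finite and fixes it pointwise. For a finite subgroup $H$ put
$$M_H=\{x\in M:\Gamma_x=H\},\qquad M^{>H}=M^H\setminus M_H .$$

**Theorem B.** *Let $M$ be a $\Gamma$-complex such that $M^H$ is a contractible PL manifold, possibly with boundary, for every finite subgroup $H$. Let $d\ge0$ be an integer with $d\ge3$ or $d\ge\dim M-1$. Then $M$ admits an equivariant strong deformation retraction onto an invariant subpolyhedron of dimension at most $d$ if and only if*
$$H^i_c(M_H;\mathbb Z)=0\quad\text{for all } i>d \text{ and all finite } H\subset\Gamma. \tag{$*_d$}$$

For free actions, results of this kind go back to Stallings [St] and Wall [W2]. Theorem B allows fixed sets of any codimension. The groups in $(*_d)$ are those by which Degrijse and Martínez-Pérez [DM] compute Bredon cohomological dimension. The proof truncates the chain complex of each stratum, as in Wall [W1], and realizes the truncation by embedded cells.

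To verify $(*_d)$ for lattices we study the singular set, as in [ADMS, L1]. A uniform argument replaces their case-by-case analysis, and we do not use their theorems.

## 2. Proof of Theorem B

Necessity of $(*_d)$ follows from the next lemma.

**Lemma 2.1.** *Suppose that a $\Gamma$-complex $M$ is $\Gamma$-homotopy equivalent to a proper cocompact $\Gamma$-space $Y$, whose underlying space is a locally finite CW complex of dimension at most $d$. Then $M$ satisfies $(*_d)$, and $H_c^*(M;\mathbb Q)\cong H_c^*(Y;\mathbb Q)$.*

*Proof.* Equivariant maps and homotopies between proper cocompact $\Gamma$-spaces are proper. They respect the closed pairs $(M^H,M^{>H})$ and $(Y^H,Y^{>H})$. This gives the second assertion, and an isomorphism $H_c^*(M_H)\cong H_c^*(Y_H)$ in sheaf cohomology. The latter groups vanish above degree $d$, because $Y_H$ is locally closed in $Y$. ∎

For the rest of this section assume $(*_d)$.

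### 2.1. Strata

A *stratum* is a connected component $U$ of some $M_H$. It is a union of open simplices, which we call the *simplices of $U$*. There are finitely many orbits of strata.

Given $U$, write $N=M^H$ and $m=\dim N$. Let $\Gamma_U$ be the setwise stabilizer of $U$, and put $W=\Gamma_U/H$ and $\Lambda=\mathbb ZW$. The group $W$ acts on $N$. It acts freely on the simplices of $U$, with finitely many orbits.

After one barycentric subdivision the following hold, and they persist under further barycentric subdivisions.

- **(S1)** A simplex of $N$ is a simplex of $U$ if and only if it has a vertex in $U$.
- **(S2)** Any two $m$-simplices of $U$ are joined by a *gallery in $U$*: a sequence of $m$-simplices in which consecutive ones share an $(m-1)$-simplex of $U$.

In (S1), "if" holds because $U$ is open in $N$. For "only if", a simplex of the subdivision has as a vertex the barycenter of the original open simplex containing its interior. Property (S2) holds because a subpolyhedron of codimension two does not disconnect a connected manifold.

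Let $C_*(U)=C_*(\overline U,\overline U\setminus U)$ be the chain complex generated by the simplices of $U$. It is a finite complex of finitely generated free $\Lambda$-modules. Its dual $\operatorname{Hom}_\Lambda(C_*(U),\Lambda)$ is the complex of finitely supported cochains, which computes $H_c^*(U)$. By $(*_d)$, the dual is exact in degrees above $d$.

### 2.2. Strata of dimension $d+1$

Suppose $m=d+1$. Each $d$-simplex of $U$ is a facet of one or two $(d+1)$-simplices of $U$. Call it *free* in the first case. Free simplices exist: otherwise, summing the values of a cochain modulo $2$ would give a surjection $H_c^{d+1}(U)\to\mathbb Z/2$.

For a $(d+1)$-simplex $\sigma$ of $U$, let $\ell(\sigma)$ be the least length of a gallery in $U$ from $\sigma$ to a simplex with a free facet. This function is $W$-invariant, hence bounded. Choose $W$-equivariantly a facet $\kappa(\sigma)$ of $\sigma$ in $U$ as follows. If $\ell(\sigma)=0$, take a free facet. Otherwise take a facet shared with a simplex on which $\ell$ equals $\ell(\sigma)-1$. Then, for $(d+1)$-simplices of $U$,
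$$\kappa(\sigma')\subset\sigma \text{ and } \sigma'\ne\sigma\quad\Longrightarrow\quad \ell(\sigma')=\ell(\sigma)+1. \tag{2}$$
In particular $\kappa$ is injective.

This proves Theorem B when $d\ge\dim M-1$. If $\dim M\le d$ there is nothing to do. Suppose $\dim M=d+1$. An automorphism of the connected manifold $M$ that fixes a top simplex pointwise is the identity, so the $(d+1)$-dimensional strata are open in $M$. Choose $\kappa$ on one such stratum in each orbit and transport it by $\Gamma$. By (2), we can equivariantly collapse every $\sigma$ through $\kappa(\sigma)$, in order of increasing $\ell$.

From now on assume $d\ge3$.

### 2.3. Truncating the chain complexes

**Lemma 2.2.** *After finitely many barycentric subdivisions, every stratum $U$ has a finitely generated free $\Lambda$-submodule $F(U)\subset C_d(U)$ such that the inclusion of*
$$D_*(U)=\big(F(U)\to C_{d-1}(U)\to\dots\to C_0(U)\big)$$
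*into $C_*(U)$ is a homology isomorphism. If $m\le d+1$, then $F(U)$ is spanned by a $W$-invariant set of $d$-simplices.*

*Proof.* Write $C_*=C_*(U)$. If $m\le d$, take $F(U)=C_d$.

If $m=d+1$, take the span of the $d$-simplices not of the form $\kappa(\sigma)$. By (2) and the boundedness of $\ell$, the map $C_{d+1}\to C_d/F(U)$ is an isomorphism. These two cases work for any subdivision.

Let $m\ge d+2$. The dual complex consists of projective modules and is exact above degree $d$, so it splits from the top down. Dualizing back gives a split exact sequence
$$0\to C_m\to\dots\to C_{d+1}\to C_d\to P\to0,\qquad P=C_d/\partial C_{d+1}.$$
Thus $P$ is stably free. If $P$ is free, the image of a section $P\to C_d$ is the required $F(U)$. It therefore suffices to show that a barycentric subdivision replaces $P$ by $P\oplus\Lambda^k$ with $k>0$.

Let $C'_*$ be the subdivided complex. For a simplex $\sigma$ put
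$$E_*(\sigma)=C_*(\operatorname{sd}\sigma,\operatorname{sd}\partial\sigma)/\mathbb Z[\sigma],$$
where $[\sigma]$ is the fundamental cycle. This is a finite acyclic complex of free abelian groups. Filtering by the original skeleta exhibits $C'_*/C_*$ as an iterated extension of the complexes $\Lambda\otimes E_*(\sigma)$, one for each orbit of simplices of $U$. Bounded contractible complexes of projectives are projective objects in the category of chain complexes. Hence
$$C'_*\cong C_*\oplus\bigoplus_\sigma\Lambda\otimes E_*(\sigma).$$
The group $E_d(\sigma)/\partial E_{d+1}(\sigma)\cong\partial E_d(\sigma)$ is free abelian, and it is nonzero when $\dim\sigma>d$. This proves the claim. ∎

### 2.4. Representing chains by embedded cells

Fix a stratum $U$ with $m\ge d+2$.

A *stacked ball* is a complex obtained from a $d$-simplex by repeatedly gluing a new $d$-simplex along one boundary facet. It is a PL $d$-ball whose $(d-2)$-skeleton lies in its boundary. A simplicial map $\psi$ from an oriented stacked ball $\Delta$ to $N$ is *admissible* if it is injective on each simplex and sends every $d$-simplex and every interior $(d-1)$-simplex to a simplex of $U$.

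**Lemma 2.3.** *Every $c\in C_d(U)$ equals $\psi_*[\Delta]$ for some admissible map $\psi:\Delta\to N$.*

*Proof.* Call two distinct $(d-1)$-simplices of $U$ *neighbors* if they are facets of a common $d$-simplex of $U$. The resulting graph is connected. Indeed, by (S1), the $(d-1)$-faces in $U$ of a given $m$-simplex are those containing a vertex in $U$. One passes between any two of them by exchanging one vertex at a time, always keeping a vertex in $U$. Consecutive simplices of a gallery in $U$ share such a face, so (S2) gives connectedness.

By (S1), every $d$-simplex of $U$ has at least $d\ge3$ facets in $U$.

Given an admissible map, call an oriented $(d-1)$-simplex of $U$ *exposed* if it is the image of a facet of $\partial\Delta$ with its boundary orientation. The last simplex added to $\Delta$ always provides an exposed simplex.

Suppose $\tau$ is exposed, and $s$ is an oriented $d$-simplex of $U$ in whose boundary $\tau$ has coefficient $-1$. Gluing on a copy of $s$ along the facet over $\tau$ gives an admissible map and adds $s$ to the chain.

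Now let $\tau$ be exposed and let $\tau''$ be a neighbor, both being facets of $s$. Orient $s$ as above, and choose a third facet $\tau'$ of $s$ in $U$. Glue on a copy of $s$ along $\tau$, and glue a copy of $-s$ to that copy along $\tau'$. The chain is unchanged, and $\tau''$ is now exposed with both orientations.

By connectedness, we can expose any $(d-1)$-simplex of $U$ with both orientations without changing the chain. We can therefore add any oriented $d$-simplex of $U$ to the chain. Start from one simplex $s_0$ and add the terms of $c-s_0$ one at a time. ∎

Choose a $\Lambda$-basis $c_1,\dots,c_k$ of $F(U)$, and admissible maps $\Delta_j\to N$ representing the $c_j$. They extend to a $W$-map
$$\psi:\widetilde\Delta=W\times\bigsqcup_j\Delta_j\longrightarrow N.$$
Since $W$ acts freely on $U$, each simplex of $U$ has finitely many preimages.

**Lemma 2.4.** *There is a $W$-map $\phi:\widetilde\Delta\to N$ which equals $\psi$ on $\partial\widetilde\Delta$, maps the interior of $\widetilde\Delta$ injectively into $U\setminus M^{(d-1)}$, and maps each ball onto a subpolyhedron.*

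*Proof.* For a simplex $\rho$ of $N$, let $\hat\rho$ be its barycenter and $\rho^*$ its dual cell. Thus $\rho^*$ is the union of the simplices $[\hat\rho_0,\dots,\hat\rho_j]$ with $\rho\subseteq\rho_0\subsetneq\dots\subsetneq\rho_j$. It is a PL ball of dimension $m-\dim\rho$, and a cone with apex $\hat\rho$. Let $\rho^\circ$ be this cone with its base removed.

The sets $\rho^\circ$ are pairwise disjoint. If $\tau$ is a facet of $s$, then $s^*$ lies in the base of $\tau^*$. If $\rho$ is a simplex of $U$, then $\rho^*\subset U$.

Write a point $x\in N$ in barycentric coordinates of $\operatorname{sd}N$, and separate the barycenters of simplices of dimension at most $d-2$ from the others. This gives *join coordinates*
$$x=(1-t)y+tz,\qquad y\in\partial\tau,\quad z\in\tau^*,\quad t\in[0,1],$$
for some $(d-1)$-simplex $\tau$. Every such triple $(y,z,t)$ defines a point. The point determines $t$; it determines $z$ if $t>0$, and $y$ if $t<1$. If $t>0$, then $x$ and $z$ lie in the same open simplex of $N$.

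Use the same notation in $\widetilde\Delta$. There the dual cells $\tilde\tau^*$ of the $(d-1)$-simplices are the edges of a forest $T$. Its inner vertices are the barycenters of the $d$-simplices, and its leaves are the barycenters of the boundary facets. A point is interior to $\widetilde\Delta$ exactly when $t>0$ and $z$ is not a leaf.

We define a $W$-map $g:T\to N$ in three steps. Write $s=\psi(\tilde s)$ and $\tau=\psi(\tilde\tau)$.

1. Send the barycenters of the $d$-simplices $\tilde s$ to pairwise distinct points $p_{\tilde s}\in s^\circ$.
2. If $\tilde\tau$ is a boundary facet contained in $\tilde s$, send $\tilde\tau^*$ linearly to the radial segment $[\hat\tau,p_{\tilde s}]\subset\tau^*$.
3. If $\tilde\tau$ is a common facet of $\tilde s$ and $\tilde s'$, send $\tilde\tau^*$ to a PL arc from $p_{\tilde s}$ to $p_{\tilde s'}$ with interior in $\tau^\circ\setminus\{\hat\tau\}$. For each $\tau$, choose these arcs disjoint from one another and from the radial segments of step 2 in $\tau^*$.

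Step 3 is possible for the following reasons. It involves only simplices $\tau$ of $U$, and for each of these there are finitely many arcs and segments. Their endpoints in the base of $\tau^*$ are distinct, because each $\tilde s$ has at most one facet over $\tau$. Finally $\dim\tau^*=m-d+1\ge3$, so general position makes them disjoint.

All choices are indexed by simplices of $U$, which $W$ permutes freely, so they can be made equivariantly.

Away from the leaves, $g$ is injective and takes values in $U\setminus M^{(d-1)}$. This includes the case in step 2 where $\tau$ is not a simplex of $U$. Indeed, distinct radial segments in $\tau^*$ meet only at $\hat\tau$, and $(\hat\tau,p_{\tilde s}]$ lies in the same open simplex as $p_{\tilde s}$.

Since $g(\tilde\tau^*)\subset\tau^*$, we can define
$$\phi\big((1-t)y+tz\big)=(1-t)\psi(y)+t\,g(z).$$
This map is continuous and equivariant, and it equals $\psi$ on the boundary. It sends the interior into $U\setminus M^{(d-1)}$. The image of each ball is a finite union of joins $\partial\tau*g(\tilde\tau^*)$, hence a subpolyhedron.

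Suppose two interior points have the same image. They have the same $t$ and the same $g(z)$, hence the same $z$. If $t<1$, their coordinates $y,y'$ satisfy $\psi(y)=\psi(y')$. Both $y$ and $y'$ lie in any $d$-simplex containing $z$, and $\psi$ is injective on that simplex. So the two points coincide. ∎

### 2.5. The retract

In one stratum $U$ from each orbit, select open $d$-cells as follows. If $m\le d+1$, take the simplices spanning $F(U)$. If $m\ge d+2$, take the cells given by Lemma 2.4. Transport these cells and the modules $F(U)$ by $\Gamma$.

Let $Z$ be the union of $M^{(d-1)}$ and all selected cells. The closed cells form finitely many orbits, so by properness they form a locally finite family. Hence $Z$ is an invariant subpolyhedron of dimension at most $d$. It is also a CW complex, obtained by attaching the selected cells to $M^{(d-1)}$.

Let $L\subset\Gamma$ be finite. We show that $Z^L$ is contractible. It consists of the $(d-1)$-skeleton of $M^L$ and the selected cells in the strata contained in $M^L$. Since $d\ge3$, it has the same $2$-skeleton as $M^L$, so it is simply connected.

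Define a cellular map $\Psi:Z^L\to M^L$ to be the inclusion on the $(d-1)$-skeleton and on the selected simplices, and by $\Psi\circ\phi=\psi$ on the other cells. It preserves the finite filtrations by the subcomplexes $\{x:|\Gamma_x|\ge j\}$.

The associated graded chain complex of $M^L$ is $\bigoplus_{U\subset M^L}C_*(U)$. On graded complexes, $\Psi$ is the identity in degrees below $d$, and it sends the $d$-cells bijectively to a $\mathbb Z$-basis of $\bigoplus F(U)$. So the graded map is the inclusion
$$\bigoplus_{U\subset M^L}D_*(U)\longrightarrow\bigoplus_{U\subset M^L}C_*(U).$$
By Lemma 2.2 and the five lemma, $\Psi$ is a homology isomorphism. Thus $Z^L$ is acyclic and simply connected, hence contractible.

Subdivide $M$ equivariantly so that $Z$ is a subcomplex. The inclusion $Z\subset M$ is a homotopy equivalence on all fixed sets. By the equivariant Whitehead theorem, $Z$ is an equivariant strong deformation retract of $M$. This proves Theorem B. ∎

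## 3. Smooth actions

Call a smooth proper action of $\Gamma$ on a manifold $X$ without boundary *tame* if there is a smooth invariant function $f:X\to[0,\infty)$ with cocompact sublevel sets and a bounded set of critical values. For $a$ larger than all critical values, call $M=\{f\le a\}$ a *core*. The normalized gradient flow of $f$ for an invariant metric gives an equivariant decomposition
$$X=M\cup_{\partial M}\big(\partial M\times[0,\infty)\big). \tag{3}$$

**Proposition 3.1.** *Suppose that the action is tame, that $X^H$ is contractible for every finite $H$, and that the image of $\Gamma$ in $\operatorname{Diff}(X)$ is virtually torsion-free. If a core satisfies $(*_d)$, with $d\ge3$ or $d\ge\dim X-1$, then $X$ has a spine of dimension at most $d$.*

*Proof.* Divide the core $M$ by a torsion-free normal subgroup of finite index in the image of $\Gamma$. The result is a compact smooth manifold with a smooth action of a finite group. It has an equivariant smooth triangulation by Illman [Il]. Lifting and subdividing makes $M$ a $\Gamma$-complex.

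Each $M^H$ is then a smoothly triangulated submanifold, hence a PL manifold. It is contractible by (3). Apply Theorem B, subdivide so that the retract is a subcomplex, and use (3) to extend the triangulation and the deformation retraction to $X$. ∎

**Remark.** Proposition 3.1 applies to the Teichmüller space of a closed surface of genus $g\ge2$. Take $f=\sum_\gamma\chi(\ell_\gamma)$, summed over the lengths of simple closed geodesics. Here $\chi$ is smooth, vanishes on $[\varepsilon,\infty)$ for a small $\varepsilon$, has $\chi'<0$ on $(0,\varepsilon)$, and tends to $\infty$ at $0$. Fenchel–Nielsen coordinates show that $df\neq0$ where $f>0$, and the sublevel sets are cocompact by Mumford's theorem. The mapping class group has a cocompact model for proper actions of dimension $4g-5$ [AM]. So Lemma 2.1 and Proposition 3.1 give a spine of that dimension. Irmer [Ir] obtains such a retract by a different method.

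## 4. Irreducible lattices

Let $\mathfrak g\neq0$ be a real semisimple Lie algebra without compact factors, of real rank $r$. Let $S$ be its symmetric space with the Killing metric, so that $\operatorname{Isom}(S)=\operatorname{Aut}(\mathfrak g)$, and put $n=\dim S$. Fixed sets of finite groups of isometries are non-empty, complete, totally geodesic and contractible.

Let $\Gamma\subset\operatorname{Aut}(\mathfrak g)$ be a lattice such that $\Gamma_0=\Gamma\cap\operatorname{Aut}(\mathfrak g)^0$ is irreducible. It is virtually torsion-free by Selberg's lemma. Define an integer $q$ in three cases.

1. If $\Gamma$ is cocompact, put $q=0$.
2. If $\Gamma$ is not cocompact and $r=1$, put $q=1$.
3. Otherwise, Margulis' arithmeticity theorem [Mo, Theorem 5.2.1 and Corollary 5.3.2] gives a $\mathbb Q$-form of $\mathfrak g$ whose adjoint group $\mathbf G$ is $\mathbb Q$-simple, with $\Gamma_0$ commensurable to $\mathbf G(\mathbb Z)$. Put $q=\operatorname{rk}_{\mathbb Q}\mathbf G$, so that $1\le q\le r$.

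In case 3, each element of $\Gamma$ conjugates a Zariski-dense subgroup of $\mathbf G(\mathbb Z)$ into $\mathbf G(\mathbb Z)$. So $\Gamma$ acts on $\mathbf G$ and $\mathfrak g$ by automorphisms defined over $\mathbb Q$.

Put $d=n-q$.

**Lemma 4.1.** *The action on $S$ is tame. For a core $M$, the group $H_c^i(M;\mathbb Z)$ vanishes for $i\ne d$, and is nonzero and free abelian for $i=d$.*

*Proof.* In case 1 take $f=0$.

In case 2 there is an invariant locally finite family of disjoint horoballs with cocompact complement [GR]. Take for $f$ a smoothing of the depth in these horoballs. Then $\partial M$ is an infinite disjoint union of horospheres. The assertion follows from the duality $H_c^i(M)\cong H_{n-i}(M,\partial M)$.

In case 3, let $\overline S$ be the Borel–Serre bordification [BS]. It is a smooth manifold with corners, with interior $S$, and it is natural under $\mathbb Q$-automorphisms of $\mathbf G$. So $\Gamma$ acts smoothly on it. The action is proper and cocompact, since this holds for a subgroup of finite index.

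In a corner chart $[0,\infty)^k\times\mathbb R^{n-k}$, the function $x_1\cdots x_k$ is independent of the chart up to a smooth positive factor. An invariant partition of unity therefore gives an invariant function $\rho$ on $\overline S$ that is locally of the form $u\,x_1\cdots x_k$, with $u$ smooth and positive. Near a boundary point with $x_1=0$ we have, on $S$,
$$x_1\partial_1\log\rho=1+x_1\partial_1\log u\ne0 .$$
So the critical set of $\rho|_S$ is closed in $\overline S$, hence cocompact. Thus $f=1/\rho$ shows that the action is tame.

For a torsion-free subgroup $\Gamma'$ of finite index, $H_c^*(M)=H^*(\Gamma';\mathbb Z\Gamma')$. By Borel–Serre duality [BS, §11.4], this is concentrated in degree $n-q$, where it is nonzero and free abelian. ∎

### 4.1. Fixed sets when $q\ge2$

Assume $q\ge2$. Let $\mathbf T$ be a maximal $\mathbb Q$-split torus, and let $\mathbf N$ be the unipotent radical of a minimal $\mathbb Q$-parabolic subgroup containing it. Since $\mathbf G$ is $\mathbb Q$-simple, its $\mathbb Q$-root system is irreducible. It has at least three positive roots, so
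$$d=n-q\ge\dim\mathbf N\ge3. \tag{4}$$
If $r=q$, then $\mathbf T$ is a maximal $\mathbb R$-split torus. In that case the restricted root system of $\mathfrak g$ is irreducible of rank at least two, and $\dim\mathbf{TN}=n$.

For irreducible $S$, part (a) below is a special case of a theorem of Berndt and Olmos [BO]. We give a direct proof because we need to analyze equality.

**Lemma 4.2.** *Let $\alpha\in\Gamma$ have prime order, and let $c$ be the codimension of $S^\alpha$ in $S$.*

*(a) We have $c\ge r$.*

*(b) If $r=q$ and $\alpha$ has odd order, then $c\ge q+2$.*

*(c) If $c=q$, then $S^\alpha$ is not contained in the core $M$.*

*Proof.* Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition at a point of $S^\alpha$. Its Cartan involution $\theta$ commutes with $\alpha$. We use the associated inner product on $\mathfrak g$. Put
$$\mathfrak h=\ker(\alpha-1),\qquad \mathfrak m=\operatorname{im}(\alpha-1).$$
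Then $\mathfrak g=\mathfrak h\oplus\mathfrak m$ orthogonally, $[\mathfrak h,\mathfrak m]\subset\mathfrak m$, and $c=\dim(\mathfrak p\cap\mathfrak m)$. The subalgebra generated by $\mathfrak m$ is normalized by $\mathfrak h$ and by $\mathfrak m$. It is thus a nonzero ideal defined over $\mathbb Q$, so it equals $\mathfrak g$.

Let $\mathfrak b$ be a maximal abelian subspace of $\mathfrak h\cap\mathfrak p$, of dimension $b$, and let $\mathfrak z$ be its centralizer in $\mathfrak p$. Then $\mathfrak z\cap\mathfrak h=\mathfrak b$. Also $\dim\mathfrak z\ge r$, because $\mathfrak z$ contains a maximal abelian subspace of $\mathfrak p$.

Choose $v\in\mathfrak b$ on which no nonzero weight of $\mathfrak b$ in $\mathfrak g$ vanishes. Let $\mathfrak n$ be the sum of the weight spaces that are positive on $v$. Every weight space is $\alpha$-invariant. The map $x\mapsto x-\theta x$ identifies $\mathfrak n$, $\alpha$-equivariantly, with the orthogonal complement of $\mathfrak z$ in $\mathfrak p$. Therefore
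$$c=(\dim\mathfrak z-b)+\dim(\mathfrak n\cap\mathfrak m). \tag{5}$$

If $\dim\mathfrak z=r$, then $\mathfrak z$ is maximal abelian in $\mathfrak p$, the element $v$ is regular, and $\mathfrak n$ is the sum of the positive restricted root spaces. In this case $\alpha$ acts on the Dynkin diagram of the restricted root system. It has $b$ orbits on the vertices, because its fixed space in $\mathfrak z$ is $\mathfrak b$.

*(a)* Since $\mathfrak m$ generates $\mathfrak g$, the algebra $\mathfrak b$ acts faithfully on $\mathfrak m$. Its weights on $\mathfrak m$ are symmetric under sign change, as $\theta\mathfrak m=\mathfrak m$. So its weights on $\mathfrak n\cap\mathfrak m$ span $\mathfrak b^*$. Hence $\dim(\mathfrak n\cap\mathfrak m)\ge b$, and (5) gives $c\ge r$.

*(b)* A real representation of a cyclic group of odd order without nonzero fixed vectors has even dimension. This applies to each weight space in $\mathfrak n\cap\mathfrak m$, so (5) gives $c\ge\dim\mathfrak z+b$.

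Suppose $c\le r+1$. If $b=0$, then $c=n$, contradicting (4). So $b=1$ and $\dim\mathfrak z=r$. Then $\alpha$ is transitive on the $r\ge2$ vertices of a connected Dynkin diagram. As its order is odd, $r\ge3$. But a finite tree with at least three vertices is not vertex-transitive.

*(c)* By (a) and (b), $r=q$ and $\alpha$ is an involution. In particular $[\mathfrak m,\mathfrak m]\subset\mathfrak h$. Equality in (a) implies that $\dim\mathfrak z=r$, and that $\mathfrak n\cap\mathfrak m$ has a basis of weight vectors $e_1,\dots,e_b$ with linearly independent weights $\lambda_1,\dots,\lambda_b$.

Let $\mathfrak l$ be the centralizer of $\mathfrak b$ in $\mathfrak k\cap\mathfrak m$. The weight decompositions give
$$\dim\mathfrak m=\dim\mathfrak l+(r-b)+2b,\qquad n=r+b+\dim(\mathfrak n\cap\mathfrak h). \tag{6}$$
We claim that the linear map
$$\mathfrak l\to\mathfrak n\cap\mathfrak h,\qquad x\mapsto[x,e_1+\dots+e_b]$$
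is injective and not surjective.

Suppose $x$ is in the kernel. Since $\operatorname{ad}x$ preserves weights, $[x,e_i]=0$ for all $i$. On $\mathfrak n$, the operator $\operatorname{ad}x$ is skew-symmetric, maps $\mathfrak n\cap\mathfrak h$ into $\mathfrak n\cap\mathfrak m$, and kills $\mathfrak n\cap\mathfrak m$. So it kills $\mathfrak n$. As $\theta x=x$, it also kills $\theta\mathfrak n$. These two subalgebras generate $\mathfrak g$, which has no compact factors. Hence $x=0$.

The image lies in the sum of the weight spaces of weights $\lambda_1,\dots,\lambda_b$. The restricted root system is irreducible of rank at least two, so $\mathfrak n$ has weights of the form $\mu,\nu,\mu+\nu$. These cannot all be among the independent weights $\lambda_i$. A weight space of $\mathfrak n$ whose weight is not one of the $\lambda_i$ lies in $\mathfrak h$, and is not contained in the image. This proves the claim.

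By (6) and the claim, $\dim\mathfrak m<n=\dim\mathbf{TN}$. So the reductive $\mathbb Q$-group $\mathbf G^\alpha$, which has codimension $\dim\mathfrak m$, meets $\mathbf{TN}$ in a $\mathbb Q$-subgroup of positive dimension. It therefore contains a non-trivial $\mathbb Q$-split torus or a non-trivial rational unipotent element. By the Jacobson–Morozov theorem, it contains a non-trivial $\mathbb Q$-split torus $\mathbf T'$ in either case.

The group $\Gamma$ preserves a lattice $\mathfrak g_{\mathbb Z}\subset\mathfrak g_{\mathbb Q}$, since a subgroup of finite index does. Each $x\in S$ defines a norm $|\cdot|_x$ on $\mathfrak g$, with $|w|_{gx}=|g^{-1}w|_x$. The function
$$x\mapsto\min\{|w|_x:0\ne w\in\mathfrak g_{\mathbb Z}\}$$
is continuous, positive and $\Gamma$-invariant, so it has a positive lower bound on $M$. However, $\mathbf T'(\mathbb R)^0$ preserves $S^\alpha$ and has an eigenvector of non-trivial weight in $\mathfrak g_{\mathbb Z}$. So this function has infimum zero on $S^\alpha$. ∎

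### 4.2. The cohomological condition

We return to arbitrary $q$, and triangulate the core $M$ as in Proposition 3.1.

**Lemma 4.3.** *Let $H$ be the stabilizer of a point of $S$, and put $m=\dim S^H$. Suppose that $S^H\not\subset M$. Suppose also that $N_{H'}(H)\ne H$ for every finite subgroup $H'\supset H$ of $\Gamma$ with $\dim S^{H'}=m-1$. Then $H_c^m(M_H;\mathbb Z)=0$.*

*Proof.* If $H'\supsetneq H$ is finite, then $S^{H'}$ is a proper totally geodesic submanifold of $S^H$. So the points with stabilizer exactly $H$ are dense in $S^H$, and all $m$-simplices of $M^H$ have stabilizer $H$. The non-empty open set $S^H\setminus M$ contains a point with stabilizer $H$. By (3), so does $\partial M$. Thus some component of the manifold $M_H$ has non-empty boundary.

Let $\sigma,\sigma'$ be $m$-simplices of $M^H$ with a common facet, and let $H'$ be the stabilizer of that facet. If $H'=H$, they belong to the same component of $M_H$. Otherwise $\dim S^{H'}=m-1$, and we can choose $\gamma\in N_{H'}(H)\setminus H$. This element preserves $M^H$, fixes the facet, and does not stabilize $\sigma$. Hence $\gamma\sigma=\sigma'$.

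Since $M^H$ is a connected manifold, it follows that $N_\Gamma(H)$ is transitive on the components of $M_H$. So every component has non-empty boundary, and its top compactly supported cohomology vanishes. ∎

**Proposition 4.4.** *The core $M$ satisfies $(*_d)$.*

*Proof.* This is trivial for $q=0$. Let $q\ge1$. For $H\ne1$ we have $\dim M^H\le d$. This follows from effectiveness of the action if $q=1$, and from Lemma 4.2(a) if $q\ge2$. So only $H=1$ remains. If $q=1$, Lemma 4.3 with $H=1$ finishes the proof.

Let $q\ge2$. Consider a point stabilizer $H\neq1$ with $\dim S^H=d$. By Lemma 4.2(a), $r=q$, and $S^L=S^H$ for every non-trivial subgroup $L\subset H$. By Lemma 4.2(c), $S^H\not\subset M$.

Let $H'\supset H$ be finite with $\dim S^{H'}=d-1$. By Lemma 4.2(b), $H'$ has no element of odd prime order, so it is a $2$-group. Its proper subgroup $H$ is therefore not self-normalizing. Lemma 4.3 now gives $H_c^d(M_H)=0$.

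The set $M_H$ is open in the singular set $M^{>1}$. Indeed, nearby stabilizers are subgroups of $H$, and the non-trivial subgroups of $H$ all have fixed set $S^H$. As $H$ varies over the stabilizers under consideration, these open sets are disjoint, and their complement in $M^{>1}$ is a subcomplex of dimension less than $d$. Consequently $H_c^i(M^{>1})=0$ for all $i\ge d$.

The exact sequence
$$H_c^{i-1}(M^{>1})\to H_c^i(M_1)\to H_c^i(M)$$
and Lemma 4.1 give $H_c^i(M_1)=0$ for $i>d$. ∎

## 5. Proof of Theorem A

Call a spine $Z$ *sharp* if $H_c^{\dim Z}(Z;\mathbb Q)\ne0$. When $Z$ is contractible, its rational chain complex is a finite projective resolution of $\mathbb Q$ over $\mathbb Q\Gamma$, and
$$H^*(\Gamma;\mathbb Q\Gamma)=H_c^*(Z;\mathbb Q).$$
A sharp spine of $G/K$ therefore has dimension $\operatorname{cd}_{\mathbb Q}\Gamma$. It suffices to construct one.

**Step 1: irreducible lattices in $\operatorname{Aut}(\mathfrak g)$.** Keep the notation of Section 4. Either $q\le1$, so that $d\ge n-1$, or $d\ge3$ by (4). Propositions 3.1 and 4.4 give a spine of dimension at most $d$. By Lemmas 2.1 and 4.1, it has dimension $d$ and is sharp.

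**Step 2: all lattices in $\operatorname{Aut}(\mathfrak g)$.** Here $\mathfrak g$ is still semisimple without compact factors. By [R, Theorem 5.22] there is a decomposition
$$\operatorname{Aut}(\mathfrak g)^0=G_1\times\dots\times G_k$$
such that each $\Gamma\cap G_i$ is an irreducible lattice in $G_i$, and the product of these lattices has finite index in $\Gamma$. The $G_i$ are precisely the minimal non-trivial connected normal subgroups that meet $\Gamma$ in a lattice. So $\Gamma$ permutes them, and permutes the factors of $S=S_1\times\dots\times S_k$ accordingly.

The stabilizer in $\Gamma$ of the index $i$ acts on $S_i$ through a group containing $\Gamma\cap G_i$ with finite index. This group is an irreducible lattice in $\operatorname{Isom}(S_i)$.

For one index $i$ in each orbit, choose a sharp spine $Z_i$ for this lattice, together with its triangulation and deformation retraction. Choose also a function $f_i$ as in the definition of tameness. Transport these data to the other factors by $\Gamma$. This is well defined by invariance under the stabilizers.

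The product of the deformations is $\Gamma$-equivariant. So $\prod Z_i$ is a spine, for the barycentric subdivision of the product cell structure. It is sharp by the Künneth formula. The function $\sum f_i$ shows that the action on $S$ is tame.

**Step 3: the general case.** Let $G,K,\Gamma$ be as in Theorem A, and put $X=G/K$. The set $X^H$ is contractible for every finite $H\subset G$ [Lü, §4].

Let $\mathfrak s$ be the largest quotient of $\operatorname{Lie}(G)$ that is semisimple without compact factors, and let $S$ be its symmetric space (a point if $\mathfrak s=0$). The adjoint action gives a homomorphism $\pi:G\to\operatorname{Aut}(\mathfrak s)$ with open image. Let $A$ be its kernel. Then $A^0$ is the product of the solvable radical of $G^0$ and the compact factors of a Levi subgroup, and $A\cap G^0$ is the preimage of the center of $G^0/A^0$.

We use two standard facts about lattices.

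- The group $\Gamma\cap A^0$ is cocompact in $A^0$, and $\Gamma\cap G^0$ projects to a lattice in $G^0/A^0$. This follows from theorems of Auslander and Mostow; see [R, Theorems 8.24 and 3.1], and [Ge] for the treatment of compact factors.
- A lattice in a connected semisimple group without compact factors contains a subgroup of finite index of the center [R, Corollary 5.17].

It follows that $\Gamma\cap A$ is cocompact in $A$, and that $\pi(\Gamma)$ is a lattice in $\operatorname{Aut}(\mathfrak s)$.

Choose $o\in S$ fixed by $\pi(K)$. The map
$$p:X\to S,\qquad gK\mapsto\pi(g)o,$$
is a $G$-equivariant smooth fiber bundle. Since $X$ and $S$ are contractible, the bundle is trivial and its fiber $V$ is a contractible manifold. Put $e=\dim V$.

Since $\Gamma\cap A$ is cocompact in $A$, preimages of closed $\pi(\Gamma)$-cocompact sets are $\Gamma$-cocompact. Composing the function from Step 2 with $p$ therefore shows that the action on $X$ is tame. In particular $\Gamma$ is finitely generated.

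By Selberg's lemma for $\operatorname{Ad}(\Gamma)$, there is a subgroup of finite index in $\Gamma$ whose torsion elements centralize $G^0$. Such an element fixes a point of $X$ and commutes with the transitive group $G^0$, so it acts trivially. Hence the image of $\Gamma$ in $\operatorname{Diff}(X)$ is virtually torsion-free.

Let $Z_S\subset S$ be a sharp spine for $\pi(\Gamma)$ as constructed in Step 2, with equivariant retraction $\varrho:S\to Z_S$. If $e=0$, then $p$ is a diffeomorphism and we are done. Assume $e\ge1$, and put $d=\dim Z_S+e$.

Give $X$ a $G$-invariant Riemannian metric, and call a tangent vector horizontal if it is orthogonal to the fibers of $p$. By homogeneity, $X$ is complete, and the length of a horizontal vector is at most a constant times the length of its projection. So geodesic segments of $S$ have horizontal lifts from any initial point above their start.

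Move each $x\in X$ along the horizontal lift of the geodesic from $p(x)$ to $\varrho(p(x))$. Geodesics in $S$ are unique and depend smoothly on their endpoints. This therefore defines an equivariant strong deformation retraction of $X$ onto the cocompact set
$$Y=p^{-1}(Z_S)\cong Z_S\times V.$$
By Lemma 2.1, a core $M$ of $X$ satisfies $(*_d)$, and
$$H_c^d(M;\mathbb Q)\cong H_c^{\dim Z_S}(Z_S;\mathbb Q)\otimes H_c^e(V;\mathbb Q)\ne0. \tag{7}$$

It remains to check the dimension hypothesis of Proposition 3.1. Suppose $d\le2$, so that $\dim Z_S\le1$. Each factor $Z_i$ in Step 2 has dimension at least one, so there is at most one factor. By (4), such a factor has $q\le1$. Hence
$$\dim X-d=\dim S-\dim Z_S\le1.$$
So Proposition 3.1 applies in all cases and gives a spine of dimension at most $d$. By (7) and Lemma 2.1, it has dimension $d$ and is sharp. This proves Theorem A. ∎
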